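\documentclass[reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{thr}{Theorem}[section]
\newtheorem{pr}[thr]{Proposition}
\newtheorem{co}[thr]{Corollary}
\newtheorem{lm}[thr]{Lemma}
\newtheorem{dt}[thr]{Definition}
\theoremstyle{remark}
\newtheorem{re}[thr]{Remark}
\newtheorem*{cl}{Claim}

\def\C{\mathbb C}
\def\R{\mathbb R}
\def\g{\mathfrak g}
\def\mg{\mathfrak m}
\def\fg{\mathfrak f}
\def\cN{\mathcal N}
\def\cH{\mathcal H}
\def\cO{\mathcal O}
\def\cF{\mathcal F}
\def\cD{\mathcal D}
\def\cL{\mathcal L}
\def\cX{\mathcal X}
\def\GL{\mathrm{GL}}
\def\SL{\mathrm{SL}}
\def\U{\mathrm{U}}
\def\loc{\mathrm{loc}}
\def\p{\partial}
\def\bp{\bar\partial}
\def\ve{\varepsilon}
\DeclareMathOperator*{\esssup}{ess\,sup}

\begin{document}

\title[The Newlander-Nirenberg theorem in the full Sobolev range]
{The Newlander-Nirenberg theorem for bundles in the full Sobolev range}
\author{Claude}
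\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a complex Lie group and $J$ a formally integrable bundle almost complex structure of class $W^{k,p}_\loc$ on a principal $G$-bundle over a complex manifold of dimension $n\geq 2$. We show that if $(k+1)p\geq 4$, then $J$ defines a holomorphic bundle outside an analytic set of codimension larger than $(k+1)p/2$, and the associated vector bundles define reflexive coherent sheaves on the whole manifold. This applies to the classes $L^4$ and $W^{1,2}$ in every dimension. Both the threshold and the codimension are optimal. We also prove that a unitary $L^2$ connection whose curvature is square integrable and of type $(1,1)$ defines a reflexive coherent sheaf, which answers a question of P\u{a}unoiu and Rivi\`ere. The proofs go by induction on the dimension and use a splitting theorem for separately holomorphic cocycles.
\end{abstract}

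\maketitle
\tableofcontents

\noindent{\bf Notations:} $D_t\subset\C$ and $B_t$ are the disc and the ball of radius $t$ centered at $0$, and $\cH^t$ is Hausdorff measure. Unless stated otherwise, lines, planes and hyperplanes are complex and parallel to the coordinate axes. The space $M_r$ of complex $r\times r$ matrices carries the Hilbert-Schmidt norm. For $g\in M_r$ we put
$$\ell(g)=\sqrt{\log(1+|g|^2)},\qquad \vartheta(g)=\min(1,|g-I|).$$
Measurable maps which agree almost everywhere (a.e.) are identified.

\section{Introduction}

Let $U$ be a complex manifold of dimension $n$, $G$ a complex Lie group with Lie algebra $\g$, and $P\to U$ a smooth principal $G$-bundle. A bundle almost complex structure (bundle ACS) is an almost complex structure $J$ on $P$ for which the projection and the $G$-action are pseudo-holomorphic. A smooth local section $\tau$ of $P$ represents $J$ by a $\g$-valued $(0,1)$-form $\alpha$, and the forms $\bp\alpha+\frac12[\alpha\wedge\alpha]$ patch to an $\mathrm{Ad}(P)$-valued $(0,2)$-form $\fg_J$ \cite[section 2]{Te}. If $G$ is a matrix group, the section $\tau s$ is $J$-pseudo-holomorphic exactly when
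\begin{equation}\label{eq}
\bp s+\alpha s=0 .
\end{equation}
For smooth $J$, local pseudo-holomorphic sections exist if and only if $\fg_J=0$. This is the bundle form, due to Koszul and Malgrange \cite{KM}, of the Newlander-Nirenberg theorem \cite{NN}.

Teleman \cite{Te} proved the same equivalence for $J$ of H\"older class $\mathcal C^\kappa$, with $\kappa>0$ not an integer, and obtained sections of class $\mathcal C^{\kappa+1}$. Gauge theory also needs Sobolev classes. The class $W^{k,p}$ is invariant under dilations when the number
$$\nu:=(k+1)p$$
equals $2n$. For vector bundles, classes with $\nu>2n$ appear in the work of Buchdahl \cite{Bu}. P\u{a}unoiu and Rivi\`ere \cite{PaR} settled the borderline case of unitary $W^{1,2}$ connections on K\"ahler surfaces. They asked whether, in higher dimension, the weak connections of Petrache and Rivi\`ere \cite{PeR} with curvature of type $(1,1)$ define reflexive sheaves. We know of no earlier integrability theorem for $\nu<2n$, where rescaling does not make $\alpha$ small.

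We show that the true threshold is $\nu=4$, in every dimension $n\geq 2$. Throughout, $k\geq0$ is an integer and $1\leq p<\infty$. We say that $J$ is of class $W^{k,p}_\loc$ if its forms $\alpha$ are. The condition $\fg_J=0$ is understood a.e.\ if $k\geq 1$, and in the sense of distributions if $k=0$, $p\geq2$. The two meanings agree for forms in $W^{1,1}_\loc\cap L^2_\loc$.

When $\nu<2n$ one cannot ask for distributional solutions of (\ref{eq}). For $G=\C^*$ and $\alpha=\bp v$ the solution is $e^{-v}$, and a function $v\in W^{k+1,p}$ may have power singularities on a dense set. We therefore impose the equation along curves.

\begin{dt}\label{weak}
A measurable local section of $P$ is weakly holomorphic if, in every holomorphic chart, its restriction to almost every line agrees a.e.\ with a continuous $J$-pseudo-holomorphic section of class $W^{1,2}_\loc$. For sections of a vector bundle we use the same definition with ``locally bounded'' in place of ``continuous''. The singular set $\Sigma_J\subset U$ is the closed set of points near which $P$ has no weakly holomorphic section.
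\end{dt}

\begin{thr}[Newlander-Nirenberg theorem for bundle ACS of class $W^{k,p}$]\label{main}
Let $n\geq 2$ and $\nu=(k+1)p\geq 4$. Let $J$ be a bundle ACS of class $W^{k,p}_\loc$ on $P$ with $\fg_J=0$.
\begin{enumerate}
\item $\Sigma_J$ is an analytic subset of $U$ of codimension $>\nu/2$. In particular its codimension is at least $3$, and it is empty if $\nu\geq 2n$.
\item Two weakly holomorphic sections differ by a holomorphic $G$-valued map. Hence these sections define a holomorphic principal $G$-bundle on $U\setminus\Sigma_J$.
\item For every finite dimensional holomorphic representation of $G$, the weakly holomorphic sections of the associated vector bundle form a reflexive coherent sheaf on $U$, which is locally free of the same rank on $U\setminus \Sigma_J$.
\end{enumerate}
\end{thr}

Neither of the two numerical bounds can be improved.

\begin{thr}\label{sharp}
Let $n\geq 2$.
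\begin{enumerate}
\item There is a bundle ACS $J$ on $\C^n\times\GL(2,\C)$, of class $W^{k,p}_\loc$ for all $(k,p)$ with $(k+1)p<4$, such that $\fg_J=0$ and $\Sigma_J=\C^n$.
\item For $3\leq m\leq n$ there is a bundle ACS $J$ on $\C^n\times\GL(m,\C)$, of class $W^{k,p}_\loc$ for all $(k,p)$ with $(k+1)p<2m$, such that $\fg_J=0$ and $\Sigma_J$ is a linear subspace of codimension $m$.
\end{enumerate}
\end{thr}

The method has a gauge invariant form.

\begin{thr}\label{YM}
Let $E$ be a smooth Hermitian vector bundle of rank $r$ on a complex manifold of dimension $n\geq2$. Let $A$ be a unitary connection of class $L^2_\loc$ on $E$ whose distributional curvature $F_A$ is in $L^2_\loc$ and satisfies $F_A^{0,2}=0$. Then the weakly holomorphic sections of $(E,\bp_A)$ form a reflexive coherent sheaf of rank $r$.
\end{thr}

The weak connections of \cite{PeR} are $L^2$ connections with $L^2$ curvature which satisfy an additional condition on slices. So Theorem \ref{YM} gives a positive answer to the question on reflexive sheaves in \cite[Introduction]{PaR}. We do not address the smooth approximation problem raised there. The closest earlier result in higher dimension is the theorem of Bando and Siu \cite{BS}, which starts from a bundle already known to be holomorphic outside a closed set of locally finite $\cH^{2n-4}$-measure. The exponent $2$ for the curvature is optimal (Remark \ref{YMsharp}).

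At and above the scale invariant regularity, weakly holomorphic sections are ordinary solutions. The next statement contains the main theorem of \cite{Te} for $n\geq2$, and extends the local trivializations of \cite{PaR} to all dimensions.

\begin{co}\label{reg}
Let $n\geq2$, $2n\leq q<\infty$, and let $J$ be a bundle ACS of class $L^q_\loc$.
\begin{enumerate}
\item If $q>2n$, then $\fg_J=0$ if and only if $P$ has a $J$-pseudo-holomorphic section of class $W^{1,q}$ near every point. If $J$ has H\"older-Zygmund class $\kappa>0$, these sections have H\"older-Zygmund class $\kappa+1$.
\item If $q=2n$ and $G=\GL(r,\C)$, then $\fg_J=0$ if and only if (\ref{eq}) has near every point a solution with $s^{\pm1}\in W^{1,t}$ for all $t<2n$. If $J$ is of class $W^{1,n}_\loc$, then $s^{\pm1}\in W^{2,t}_\loc$ for all $t<n$.
\end{enumerate}
\end{co}

Theorems \ref{main} and \ref{YM} come from one effective statement. Let $G\subset\SL(r,\C)$ be a closed complex subgroup. We measure a $\g$-valued $(0,1)$-form $\alpha$ on a bounded domain $\Omega$ in one of two ways.
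\begin{itemize}
\item[(S)] $\cN(\alpha,\Omega)=\|\alpha\|_{W^{k,p}(\Omega)}$, where $(k+1)p\geq4$.
\item[(U)] $\cN(\alpha,\Omega)=\|A\|_{L^2(\Omega)}+\|F_A\|_{L^2(\Omega)}$, where $A=\alpha-\alpha^*$. In this case $G$ is $\GL(r-1,\C)$, embedded by $g\mapsto\mathrm{diag}(g,\det g^{-1})$.
\end{itemize}
We call $\alpha$ {\it admissible} if $\cN(\alpha,\Omega)<\infty$ and $\bp\alpha+\alpha\wedge\alpha=0$.

\begin{thr}\label{eff}
In both cases, and for every $n\geq2$, there are constants $R,\Lambda\geq 1$ with the following property. For every $\delta>0$ there is $\ve>0$ such that, for each admissible $\alpha$ with $\cN(\alpha,D_R^n)\leq\ve$, equation (\ref{eq}) has a weakly holomorphic solution $s:D_1^n\to G$ with
$$\int_{D_1^n}\ell(s)\leq\Lambda,\qquad \int_{D_1^n}\vartheta(s)\leq\delta .$$
\end{thr}

Smallness is assumed at a single scale, and no monotonicity formula is available. For $n=2$ we use $L^2$ estimates on the complex hyperbolic ball. For $n\geq3$, induction gives solutions on most hyperplanes of three parallel families. Their ratios form a separately holomorphic cocycle, and the main step (Proposition \ref{split}) is to split it. Analyticity of the singular set then follows from an extension theorem of Siu \cite{Si}.

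The idea of deriving regularity from separate analyticity on almost all slices goes back to the treatment of weakly holomorphic subbundles by Uhlenbeck and Yau \cite{UY}. We also use the doubly orthogonal bases of Bergman, which Zahariuta \cite{Za} and Nguyen Thanh Van and Zeriahi applied to cross theorems (see \cite{Ng}).

\section{Separately holomorphic maps and cocycles}

\subsection{Matrix groups and slices}

The following known fact reduces local existence to matrix groups.

\begin{lm}\label{group}
A simply connected complex Lie group $G$ is isomorphic to a closed complex subgroup of some $\SL(r,\C)$.
\end{lm}
\begin{proof}
$G$ has a faithful holomorphic representation $\rho$ \cite[section 16.3]{HN}. The group $\rho([G,G])$ is algebraic \cite[Corollary 7.9]{Bo}, hence closed. The quotient $G/[G,G]$ is a vector group, so it has a faithful unipotent representation $\rho'$ with closed image. Then $\rho\oplus\rho'$ is a closed embedding. Add the inverse of its determinant as a last summand.
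\end{proof}

From now on $G\subset \SL(r,\C)$ is a closed complex subgroup, unless we say otherwise. It is a closed analytic subset of $M_r$. Let $\mg$ be a complex complement of $\g$ in $M_r$. For a small neighborhood $\mg_0$ of $0$ in $\mg$, the map
\begin{equation}\label{tube}
G\times\mg_0\to\GL(r,\C),\qquad (g,Y)\mapsto g\exp Y,
\end{equation}
is biholomorphic onto an open set. We call $g$ and $Y$ the $G$-part and the $\mg$-part of $g\exp Y$. For $g,h\in G$ we have
\begin{equation}\label{subadd}
\begin{aligned}
\ell(gh)&\leq\ell(g)+\ell(h), & \ell(g^{-1})&\leq C\ell(g),\\
\vartheta(gh)&\leq C(\vartheta(g)+\vartheta(h)), &\quad \vartheta(g^{-1})&\leq C\vartheta(g).
\end{aligned}
\end{equation}

Let $\alpha=a\,d\bar z$ on a disc, with $a\in L^2_\loc$. A {\it solution} is a locally bounded matrix or vector valued function $s$ with $s_{\bar z}+as=0$ in the sense of distributions. It lies in $W^{1,2}_\loc$, and it is continuous if $a\in L^3_\loc$. If $s,s'$ are solutions and $s$ is $G$-valued, then $s^{-1}s'$ is holomorphic. So $s=s'$ as soon as they agree on a set of positive measure. We call this the identity principle.

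In several variables, a measurable map is {\it separately $\alpha$-holomorphic} if it is a solution on almost every line in each coordinate direction. For $\alpha=0$ we say separately holomorphic. Questions of measurability are dealt with in section \ref{meas}.

If $\alpha$ is admissible on $\Omega\times\Omega'$, its pull-back to $\Omega\times\{y\}$ is admissible for a.e.\ $y$, and
\begin{equation}\label{slice}
\int_{\Omega'}\cN(\alpha,\Omega\times\{y\})\,dy\leq C\,\cN(\alpha,\Omega\times\Omega').
\end{equation}
This is Fubini's theorem. For the identities which hold in the sense of distributions, one tests against products of functions taken from countable dense families. Admissibility is locally invariant under holomorphic changes of coordinates. In case (S), the Sobolev inequality on discs and bidiscs gives
\begin{equation}\label{sob}
\|\alpha\|_{L^4}\leq C\,\cN(\alpha)\qquad\hbox{in dimensions $1$ and $2$.}
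\end{equation}

\subsection{Crosses}

Call a measurable set $E\subset D_1$ {\it large} if $D_1\setminus E$ has area $<1/6$. The restriction map from the Bergman space $A^2(D_2)$ to $L^2(E)$ is then compact and injective. So $A^2(D_2)$ has an orthogonal basis $(b_\mu)_{\mu\geq0}$ which is orthonormal in $L^2(E)$. We order it so that $\gamma_\mu:=\|b_\mu\|_{L^2(D_2)}$ increases. Then
\begin{equation}\label{basis}
\gamma_\mu\geq 2^{\mu+1},\qquad \sup_{D_{1/2}}|b_\mu|\leq C\gamma_\mu^{1/4},
\end{equation}
with $C$ independent of $E$. The first inequality follows from the min-max principle, since $\|f\|_{L^2(D_1)}\leq2^{-\mu-1}\|f\|_{L^2(D_2)}$ when $f$ vanishes to order $\mu$ at $0$. For the second, apply the sub-mean value inequality to $\log|b_\mu|$ on a disc of radius $1/2$ contained in $D_1$. The part of this disc in $E$ contributes at most a constant. The rest has less than a quarter of the area, and $|b_\mu|\leq C\gamma_\mu$ there.

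We complete $(b_\mu)$ to an orthonormal basis of $L^2(E)$ and give the added vectors the weight $\gamma_\mu=\infty$. A function $\sum f_\mu b_\mu\in L^2(E)$ extends to an element of $A^2(D_2)$ if and only if $\sum\gamma_\mu^2|f_\mu|^2<\infty$, and this sum is the squared norm of the extension.

For large sets $E_1,E_2$ put $X_t=(E_1\times D_t)\cup(D_t\times E_2)$. A measurable map on the cross $X_t$ is separately ($\alpha$-)holomorphic if it is holomorphic (a solution) on almost every disc $\{c\}\times D_t$, $c\in E_1$, and $D_t\times\{c\}$, $c\in E_2$. The next two lemmas are variants of known results \cite{Za}, \cite{Sh}. We prove them in the form we need.

\begin{lm}\label{cross}
Let $f$ take values in a separable Hilbert space.
\begin{enumerate}
\item If $f\in L^2(X_2)$ is separately holomorphic, there is a holomorphic map $\hat f$ on $D_{1/2}^2$ with $\hat f=f$ a.e.\ on $X_2\cap D_{1/2}^2$ and $\sup|\hat f|\leq C\|f\|_{L^2(X_2)}$. The constant is absolute.
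\item If $f$ is separately holomorphic on $X_3$, then $\hat f$ exists without any assumption of integrability.
\end{enumerate}
\end{lm}
\begin{proof}
(1) Let $b^i_\mu$, $\gamma^i_\mu$ be the bases and weights of $E_i$. Expand $f=\sum f_{\mu\mu'}\,b^1_\mu\otimes b^2_{\mu'}$ on $E_1\times E_2$. Only finite weights occur, and $\sum\gamma^1_\mu\gamma^2_{\mu'}|f_{\mu\mu'}|^2\leq\|f\|^2_{L^2(X_2)}$. By (\ref{basis}) and the Cauchy-Schwarz inequality, the series converges uniformly on $D_{1/2}^2$ to a map $\hat f$ with
$$|\hat f|\leq C\|f\|_{L^2(X_2)}\Big(\sum(\gamma^1_\mu\gamma^2_{\mu'})^{-1/2}\Big)^{1/2}\leq C\|f\|_{L^2(X_2)} .$$
It equals $f$ on $(E_1\times E_2)\cap D_{1/2}^2$, and therefore on $X_2\cap D_{1/2}^2$ by the identity principle.

(2) The $L^2(D_2)$-norm of $f$ is finite on almost every disc of the cross. Replace $E_1,E_2$ by large subsets on which these norms are bounded, apply (1), and use the identity principle on the discarded discs.
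\end{proof}

\begin{lm}\label{hartogs}
A measurable, separately holomorphic map $f$ from an open subset of $\C^n$ to an arbitrary complex Lie group agrees a.e.\ with a holomorphic map.
\end{lm}
\begin{proof}
The statement is local, so let $f$ be defined on $D_3^n$. For vector valued $f$ we use induction on $n$. The map is holomorphic on almost every hyperplane $z_1=c$ and $z_2=c$. So Lemma \ref{cross} (2) applies, with $E_i=D_1$ and with values in the Bergman space of $D_2^{n-2}$.

Now let the target be any complex Lie group, and first let $n=2$. For a.e.\ $c$ two things hold. The map $z_1\mapsto f(z_1,\cdot)$, with values in the continuous maps on $\bar D_2$, is approximately continuous at $c$. For a.e.\ $z_2$, $f(c,z_2)$ is the value at $c$ of the holomorphic representative of $f(\cdot,z_2)$. Fix such a $c$. For small $t>0$ the map
$$F(z_1,z_2)=f(c,z_2)^{-1}f(c+tz_1,z_2)$$
sends a suitable cross $X_2$ into an exponential chart. Apply Lemma \ref{cross} to $\log F$, and the identity theorem on the remaining lines. This shows that $f$ is holomorphic near $\{c\}\times D_{1/2}$.

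For any $n$, let $\xi_j=f^{-1}\p_jf$, computed along the $z_j$-lines. The result just proved, applied on almost every plane, shows that $\xi_j$ is separately holomorphic, hence holomorphic. It also shows that $\xi=\sum\xi_jdz_j$ satisfies the Maurer-Cartan equation. So locally $\xi=f_0^{-1}df_0$ with $f_0$ holomorphic. The map $ff_0^{-1}$ is constant on almost every line, hence a.e.\ constant.
\end{proof}

\subsection{Splitting a separately holomorphic cocycle}

In this subsection $(i,j,m)$ runs over the cyclic permutations of $(1,2,3)$.

\begin{pr}\label{split}
Let $n\geq3$. There are $\delta_0,C>0$, depending only on $n$ and $r$, with the following property. Let $E_1,E_2,E_3$ be large. Let
$$h_{ij}:\{z\in D_2^n\mid z_i\in E_i,\ z_j\in E_j\}\to M_r$$
be measurable, and holomorphic in the variables other than $z_i,z_j$. Assume that $|h_{ij}-I|\leq\delta\leq\delta_0$, and that $h_{12}h_{23}h_{31}=I$ a.e.\ on the common domain. Then there are measurable maps
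$$g_i:\{z\in D_{1/2}^n\mid z_i\in E_i\}\to M_r,$$
holomorphic in the variables other than $z_i$, such that $g_i=h_{ij}g_j$ a.e.\ and
$$\int_{E_i\cap D_{1/2}}\sup|g_i-I|^2\,dz_i\leq C\delta^2 .$$
The supremum is taken over the other variables.
\end{pr}
\begin{proof}
Let $V=A^2(D_2^{n-3},M_r)$ and $\cL=L^2(E_1\times E_2\times E_3,V)$. Expand $f\in\cL$ in the product basis, with coefficients $f_\mu\in V$, $\mu=(\mu_1,\mu_2,\mu_3)$. The elements with a square integrable holomorphic extension to $z_m\in D_2$ form a Hilbert space $\cL_m\subset\cL$, with norm
$$\|f\|_m^2=\sum_\mu(\gamma^m_{\mu_m})^2|f_\mu|^2 .$$
Left multiplication by $h_{ij}-I$ has norm at most $\delta$, both on $\cL_m$ and on $\cL$.

Divide the multi-indices into three classes, putting $\mu$ in class $m$ if $m$ is the first index for which $\gamma^m_{\mu_m}$ is the smallest of the three weights. Let $\Pi_1,\Pi_2,\Pi_3$ be the corresponding orthogonal projections of $\cL$. Their sum is the identity. For $f\in\cL_l$, where $l$ is any index,
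$$\|\Pi_mf\|_m\leq\|\Pi_mf\|_l\leq\|f\|_l .$$
Hence
$$(Tf)_i=\Pi_jf_m-\Pi_mf_j$$
defines an operator $T:\bigoplus_m\cL_m\to\bigoplus_i(\cL_j\cap\cL_m)$ whose norm is bounded by an absolute constant. It satisfies
\begin{equation}\label{homotopy}
(Tf)_i-(Tf)_j=f_m-\Pi_m(f_1+f_2+f_3).
\end{equation}
For small $\delta$, the contraction principle solves the system
$$g_i=I+(Tf)_i,\qquad f_m=(h_{ij}-I)g_j,$$
with $\|g_i-I\|_j+\|g_i-I\|_m\leq C\delta$.

We claim that the errors $c_m=g_i-h_{ij}g_j$ vanish. By (\ref{homotopy}) we have $c_m=-\Pi_m(f_1+f_2+f_3)$, so $c_1,c_2,c_3$ are mutually orthogonal in $\cL$. The cocycle relation gives $c_3+h_{12}c_1+h_{12}h_{23}c_2=0$. Therefore
$$\sum_m\|c_m\|_\cL^2=\|c_1+c_2+c_3\|_\cL^2=\|(h_{12}-I)c_1+(h_{12}h_{23}-I)c_2\|^2_\cL\leq C\delta^2\sum_m\|c_m\|_\cL^2 ,$$
which proves the claim for small $\delta$. Note that $c_m=0$ holds in $\cL_m$, that is, for all $z_m\in D_2$.

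For a.e.\ $z_i\in E_i$, the map $g_i-I$ is a $V$-valued separately holomorphic $L^2$ function on a cross in the variables $(z_j,z_m)$. Lemma \ref{cross} (1) extends it and gives the estimate. The extension is given by a series, so it is measurable in $z_i$.
\end{proof}

\section{The Sobolev version of the Newlander-Nirenberg theorem for bundles}

\subsection{The case \texorpdfstring{$n=1$}{n=1}}

\begin{lm}\label{one}
Let $a$ be a $\g$-valued $L^4$ function on a disc.
\begin{enumerate}
\item If a solution takes values in the image of (\ref{tube}), then its $G$-part is a solution and its $\mg$-part is holomorphic.
\item There is a $G$-valued solution near every point.
\item A matrix solution which is $G$-valued on a set of positive measure is $G$-valued everywhere.
\end{enumerate}
\end{lm}
\begin{proof}
The vector $-as$ is tangent to the orbit $Gs$, so (1) follows from the chain rule. On a disc of radius $t$, the Cauchy transform $\mathcal C$ satisfies $\|\mathcal C(as)\|_\infty\leq Ct^{1/2}\|a\|_4\|s\|_\infty$. For small $t$ the equation $s=I-\mathcal C(as)$ thus has a solution close to $I$, and its $G$-part proves (2). By (2), any solution is locally $gf$, with $g$ $G$-valued and $f$ holomorphic. So $\{s\in G\}$ is an analytic subset of the disc, which gives (3).
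\end{proof}

\begin{lm}\label{max}
Let $0<t_1<t_2<t_3$. In both cases (S) and (U), every solution $s$ on $D_{t_3}$ satisfies
$$\esssup_{D_{t_2}}\ell(s)\leq C\Big(1+\cN(\alpha,D_{t_3})+\int_{D_{t_3}\setminus D_{t_1}}\ell(s)\Big).$$
\end{lm}
\begin{proof}
Let $\varphi=\ell^2$, let $L\geq0$ be its Levi form, and put $u=\varphi\circ s$. For any smooth map $s$ the chain rule gives
$$u_{z\bar z}=2\,\mathrm{Re}\,\p_z\big(\p\varphi(s_{\bar z})\big)+L(s_z)-L(s_{\bar z}).$$
By approximation this holds for $s\in W^{1,2}_\loc\cap L^\infty_\loc$. For a solution it yields
\begin{equation}\label{subsol}
u_{z\bar z}\geq2\,\mathrm{Re}\,\p_zb-|a|^2,\qquad b=-\frac{\langle as,s\rangle}{1+|s|^2},\quad |b|\leq|a| .
\end{equation}
In case (S), by (\ref{sob}), the Cauchy transform of $b$ and the logarithmic potential of $|a|^2$ provide a function $w$ such that
\begin{equation}\label{w}
u-w\hbox{ is subharmonic},\qquad |w|\leq C(1+\cN)^2 .
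\end{equation}
In case (U) let $\nabla=d+A$. Then $\nabla_{\bar z}s=0$, $\nabla_{\bar z}\nabla_zs=F_{\bar zz}s$ and $u_z=\langle\nabla_zs,s\rangle/(1+|s|^2)$. Hence
$$u_{z\bar z}=L(\nabla_zs)+\frac{\langle F_{\bar zz}s,s\rangle}{1+|s|^2}\geq-C|F_A| .$$
The product rules used here are valid because $s\in W^{1,2}_\loc\cap L^\infty_\loc$, while $A$ and $\nabla_zs$ are in $L^2_\loc$, and $dA$ and $\p_{\bar z}\nabla_zs$ are in $L^1_\loc$. The logarithmic potential of $|F_A|$ again gives (\ref{w}).

The function $v=u-w+\sup|w|$ is subharmonic and $v\geq u\geq0$. For such a function, $v^{1/2}$ at the center of a disc is at most a constant times its mean over the disc \cite[Theorem 9.20]{GT}. Apply this on small discs centered on $\p D_{t_2}$, and then use the maximum principle.
\end{proof}

\subsection{The case \texorpdfstring{$n=2$}{n=2}}

For $W^{1,2}$ forms and the general linear group, the next result is due to \cite{PaR}, with a different proof.

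\begin{pr}\label{two}
There are $\rho,\ve,C>0$ with the following property. Let $\alpha$ be a $\g$-valued $(0,1)$-form on $B_1\subset\C^2$ with $\bp\alpha+\alpha\wedge\alpha=0$ and $e:=\|\alpha\|_{L^4}\leq\ve$. Then (\ref{eq}) has a solution $s:D_\rho^2\to G$ with $\|s-I\|_{W^{1,2}}\leq Ce$.
\end{pr}
\begin{proof}
{\it Step 1: a good radius.} Apply the weak type inequality for the maximal function to $t\mapsto\int_{|z|=t}|\alpha|^4$. It gives a radius $t\in[\frac12,1)$ such that
\begin{equation}\label{shell}
\int_{t-\tau<|z|<t}|\alpha|^4\leq C\tau e^4\qquad\hbox{for all }\tau>0 .
\end{equation}
After a dilation we may assume $t=1$. Let $\varrho=1-|z|^2$, and give $B_1$ the complete homogeneous K\"ahler metric $\omega=-i\p\bp\log\varrho$. We have $\omega\geq\varrho^{-1}i\p\bp|z|^2$ and $dV_\omega=c\varrho^{-3}dV$. So $|\alpha|_\omega^4dV_\omega\leq C\varrho^{-1}|\alpha|^4dV$. On a geodesic ball $\mathsf B(x,1)$ the function $\varrho$ is comparable to $\varrho(x)$. Thus (\ref{shell}) gives
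\begin{equation}\label{uloc}
\|\alpha\|_{L^4(\mathsf B(x,1),\omega)}\leq Ce\qquad\hbox{for all }x\in B_1 .
\end{equation}

{\it Step 2: a matrix solution.} In this step all norms refer to $\omega$. The canonical bundle $K$ has curvature $3\omega$. Let $L^2_q$ be the space of square integrable $(2,q)$-forms with values in $K\otimes M_r$. Let $\cD_q\subset L^2_q$ be the common domain of $\bp$ and $\bp^*$, with the graph norm. Since $\omega$ is complete, test forms are dense in $\cD_q$, and the Bochner-Kodaira-Nakano inequality gives
\begin{equation}\label{BKN}
\|v\|^2\leq C(\|\bp v\|^2+\|\bp^*v\|^2),\qquad v\in\cD_q,\ q=1,2
\end{equation}
(see \cite[Chapter VIII]{De}). Hence $L^2_1=\bp\cD_0\oplus\bp^*\cD_2$, and the operator $(v,w)\mapsto\bp v+\bp^*w$ from $\cD_0\oplus\cD_2$ to $L^2_1$ has a bounded right inverse.

For $v\in\cD_q$, the interior elliptic estimate and the embedding $W^{1,2}\subset L^4$ bound $\|v\|_{L^4(\mathsf B(x,1))}$ by the graph norm of $v$ on $\mathsf B(x,2)$. By homogeneity the constant does not depend on $x$. Combine this with (\ref{uloc}) and H\"older's inequality, square, and integrate over $x$. We get
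\begin{equation}\label{mult}
\big\|\,|\alpha|\,|v|\,\big\|\leq Ce\|v\|_{\cD_q}.
\end{equation}
The section $s_0=I\otimes(dz_1\wedge dz_2)^{\otimes2}$ belongs to $\cD_0$. So for small $e$ we can solve
$$\bp v+\alpha v+\bp^*w=-\alpha s_0,\qquad \|v\|_{\cD_0}+\|w\|_{\cD_2}\leq Ce .$$
Put $s=s_0+v$ and $f=\bp^*w=-(\bp+\alpha)s$. The identity $(\bp+\alpha)^2s=0$ holds for smooth $s$. It extends to $s\in W^{1,2}_\loc\subset L^4_\loc$ by approximation. So $\bp f=-\alpha\wedge f$. For a test form $\phi$ of type $(2,2)$, (\ref{mult}) and (\ref{BKN}) now give
$$|\langle f,\bp^*\phi\rangle|=|\langle\alpha\wedge f,\phi\rangle|\leq Ce\|f\|\,\|\bp^*\phi\| .$$
Let $\phi\to w$ in $\cD_2$. Then $\|f\|^2\leq Ce\|f\|^2$, so $f=0$ for small $e$. Thus $s$, viewed as a matrix function, solves (\ref{eq}), and $\|s-I\|_{W^{1,2}(B_{1/2})}\leq Ce$.

{\it Step 3: reduction to $G$.} Dilate so that this estimate holds on $D_3^2$. On almost every line we have $a\in L^4$ and $s\in W^{1,2}\subset L^{12}$. So $s_{\bar z}\in L^3$ and $s$ is continuous there. By Chebyshev's inequality and the interior $W^{1,3}$ estimate, there are large sets $E_1,E_2$ with $|s-I|\leq Ce$ on $X_2$. On this cross the $\mg$-part $Y$ of $s$ is separately holomorphic, by Lemma \ref{one} (1). Lemma \ref{cross} extends it to a holomorphic map $\hat Y$ with $|\hat Y|\leq Ce$. The map $s\exp(-\hat Y)$ solves (\ref{eq}) on $D_{1/2}^2$ and is $G$-valued on the cross. By Lemma \ref{one} (3) it is $G$-valued a.e. It satisfies the required estimate on $D_{1/4}^2$.
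\end{proof}

\begin{co}\label{planes}
In both cases (S) and (U):
\begin{enumerate}
\item Theorem \ref{eff} holds for $n=2$.
\item For every admissible $\alpha$ on a bidisc, (\ref{eq}) has a weakly holomorphic $G$-valued solution on the whole bidisc.
\item In every dimension, if $\alpha$ is admissible, then a separately $\alpha$-holomorphic map is separately $\alpha$-holomorphic in every holomorphic chart.
\end{enumerate}
\end{co}
\begin{proof}
(1) The solution in Proposition \ref{two} is weakly holomorphic, since the argument at the start of Step 3 applies in any chart. With (\ref{sob}) this settles case (S). In case (U), Lemma \ref{uhl} gives a unitary gauge transformation $\gamma\in W^{1,2}$ with $\|A^\gamma\|_{L^4}\leq C\cN$. Since $d\gamma=\gamma A^\gamma-A\gamma$, Poincar\'e's inequality allows us to multiply $\gamma$ by a constant so that $\|\gamma-I\|_{L^2}\leq C\cN$. If $s'$ is the solution for $(A^\gamma)^{0,1}$, take $s=\gamma s'$.

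(2) The norms $\|\alpha\|_{L^4}$ in case (S) and $\|F_A\|_{L^2}$ in case (U) are invariant under dilations and small on small balls. So the same argument gives solutions near every point. Their ratios are holomorphic by Lemma \ref{hartogs}. They define a holomorphic $G$-bundle on the bidisc, which is trivial by Grauert's theorem \cite{Gr}.

(3) Locally, a change of coordinates is a composition of permutations and of maps $z'=(F(z),z_2,\dots,z_n)$. For such a map the $z'_1$-lines are the $z_1$-lines, and each $z'_j$-line lies in a $(z_1,z_j)$-plane. On almost every such plane, (2) and Lemma \ref{hartogs} write our map as a weakly holomorphic solution times a holomorphic map. So it is a solution on almost every $z'_j$-line.
\end{proof}

\begin{lm}\label{fill}
Let $\alpha$ be admissible on $D_3^2$. Assume that $D_1\setminus E_i$ has area $<1/12$ for $i=1,2$, and let $s:X_3\to G$ be separately $\alpha$-holomorphic.
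\begin{enumerate}
\item There is a unique separately $\alpha$-holomorphic map $\hat s:D_{1/2}^2\to G$ which agrees with $s$ on $X_3\cap D_{1/2}^2$.
\item There are constants $R_2,\ve_2,C$ such that, if $\alpha$ is admissible on $D_{R_2}^2$ and $\cN(\alpha,D_{R_2}^2)\leq\ve_2$, then $\int\ell(\hat s)\leq C\big(1+\int_{X_3}\ell(s)\big)$.
\end{enumerate}
\end{lm}
\begin{proof}
(1) Let $g$ be given by Corollary \ref{planes} (2), and apply Lemma \ref{cross} (2) to $f=g^{-1}s$. The extension $\hat f$ is $G$-valued on a set of positive measure, hence everywhere. Take $\hat s=g\hat f$. Uniqueness follows from the identity principle.

(2) By Corollary \ref{planes} (1) we may choose $g$ with $\int_{D_3^2}\ell(g)\leq C$. Put $M=1+\int_{X_3}\ell(s)$, so that $\int_{X_3}\ell(f)\leq CM$. Remove from each $E_i$ a set of area at most $1/12$, so that $\int\ell(f)\leq CM$ on each remaining disc. Lemma \ref{max}, with $\alpha=0$, gives $\ell(f)\leq CM$ on the remaining cross $X_2$. Lemma \ref{cross} (1) then gives $\ell(\hat f)\leq CM$.
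\end{proof}

\subsection{The case \texorpdfstring{$n\geq3$}{n>2}}

\begin{proof}[Proof of Theorem \ref{eff}]
Assume the theorem in dimension $n-1$. After a dilation, it produces solutions on $D_4^{n-1}$ from forms on $D_R^{n-1}$, for some $R\geq 4$. Let $\alpha$ be admissible, with $e=\cN(\alpha,D_R^n)>0$. We write $o(1)$ for quantities which tend to $0$ with $e$, uniformly in $\alpha$. The constants $C$ do not depend on $\alpha$ or on $\delta$. By Corollary \ref{planes} (3) and a final dilation, it is enough to find a separately $\alpha$-holomorphic $G$-valued map $s$ on some fixed polydisc, with $\int\ell(s)\leq C$ and $\int\vartheta(s)=o(1)$.

{\it Step 1: solutions on hyperplanes.} For $i=1,2,3$ let $E_i$ be the set of $c\in D_1$ such that $\alpha$ is admissible on $\{z_i=c\}$, with $\cN\leq\sqrt e$ there. By (\ref{slice}), $D_1\setminus E_i$ has area $o(1)$. The induction hypothesis and a measurable selection give measurable maps
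$$s_i:\{z\in D_4^n\mid z_i\in E_i\}\to G .$$
On each hyperplane $z_i=c$ the map $s_i$ is separately $\alpha$-holomorphic, with $\int\ell(s_i)\leq C$ and $\int\vartheta(s_i)=o(1)$.

{\it Step 2: the cocycle is uniformly close to $I$.} For $i\neq j$ put $h_{ij}=s_i^{-1}s_j$. By Lemma \ref{hartogs}, for a.e.\ $(z_i,z_j)\in E_i\times E_j$ this map is holomorphic in the other $n-2$ variables. Fix $z_i\in E_i$. Apply Lemma \ref{max} along the $z_j$-lines of the hyperplane and use (\ref{slice}). This gives
$$\int_{D_4^{n-2}}\esssup_{z_j\in D_1}\ell(s_i)\leq C .$$
By (\ref{subadd}), $\int_{D_4^{n-2}}\ell(h_{ij})\leq C$ for a.e.\ $(z_i,z_j)$. Apply Lemma \ref{max} with $\alpha=0$ in each variable in turn. We obtain $|h_{ij}|\leq C$ on $D_3^{n-2}$.

We use the following consequence of Montel's theorem.
\begin{itemize}
\item[(M)] If $h$ is holomorphic on $D_3^{n-2}$, $|h|\leq C$ and $\int_{D_1^{n-2}}\vartheta(h)=o(1)$, then $\sup_{D_2^{n-2}}|h-I|=o(1)$.
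\end{itemize}
Put $m_{ij}(z_i,z_j)=\sup_{D_2^{n-2}}|h_{ij}-I|$. The integral of $\vartheta(h_{ij})$ over all variables is $o(1)$. So (M) and Chebyshev's inequality give $\int_{E_i\times E_j}m_{ij}=o(1)$. After removing sets of area $o(1)$ from the $E_i$, we may assume
$$\int_{E_j}m_{ij}(z_i,z_j)\,dz_j=o(1)\qquad\hbox{uniformly in }z_i\in E_i .$$
For $z_3\in E_3$ we have $h_{12}-I=(h_{13}-h_{23})h_{32}$, and therefore
$$|h_{12}-I|\leq C\big(m_{13}(z_1,z_3)+m_{23}(z_2,z_3)\big)\qquad\hbox{a.e.\ on }E_1\times E_2\times E_3\times D_1^{n-3}.$$
Integrate in $(z_3,\dots,z_n)$ and apply (M) again. We get $m_{12}=o(1)$, uniformly for a.e.\ $(z_1,z_2)\in E_1\times E_2$. The same holds for $m_{23}$ and $m_{31}$.

{\it Step 3: gluing.} Proposition \ref{split} gives maps $g_i$ with $g_i=h_{ij}g_j$. After again removing sets of area $o(1)$, we have $|g_i-I|=o(1)$ uniformly. Replace each $g_i$ by its $G$-part. This preserves the holomorphy. It also preserves the relation $g_i=h_{ij}g_j$, because $h_{ij}$ is $G$-valued. Now $s_1g_1=s_2g_2$ where both are defined. We obtain a $G$-valued map $s$ on
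$$\cX=\{z\in D_{1/2}^n\mid z_1\in E_1\hbox{ or }z_2\in E_2\}.$$
It is separately $\alpha$-holomorphic on almost all of these hyperplanes, and
\begin{equation}\label{onX}
\int_\cX\ell(s)\leq C,\qquad\int_\cX\vartheta(s)=o(1).
\end{equation}

{\it Step 4: extension.} On almost every $(z_1,z_2)$-plane, $\alpha$ is admissible, though not necessarily small. Apply Lemma \ref{fill} (1) there, after a dilation by the factor $6$. This extends $s$ to $D_{1/12}^n$, as a solution on almost every $z_1$-line and $z_2$-line. On a $z_1$-line the extension is the unique solution with the given values on $E_1$, so it is jointly measurable (section \ref{meas}).

Let $j\geq3$. On almost every $(z_1,z_j)$-plane, $s$ is a solution on almost all $z_1$-lines, and on almost all $z_j$-lines with $z_1\in E_1$. Apply Lemma \ref{fill} (1) in this plane, with the whole disc as second set. The cross now contains the smaller bidisc, so $\hat s=s$ there. Thus $s$ is separately $\alpha$-holomorphic on $D_{1/72}^n$. The complement of $\cX$ has measure $o(1)$, so $\int\vartheta(s)=o(1)$.

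{\it Step 5: the bound for $\ell(s)$ outside $\cX$.} Dilate so that $s$ is defined on $D_{10}^n$. The sets $D_{10}\setminus E_i$ have area $o(1)$, and (\ref{onX}) still holds. Write $z=(z_1,z_2,z'')$. For $x=(x_1,x'')\in D_1^{n-1}$ and $\lambda\in D_1^{n-2}$ consider the tilted plane
$$H_{x,\lambda}=\{z\mid (z_1,z_2)\in D_7\times D_2,\ z''=x''+(z_1-x_1)\lambda\},$$
and let $H'_{x,\lambda}$ be its part where $|z_1|>2$. For fixed $\lambda$ these planes are parallel. So, by Corollary \ref{planes} (3), for a.e.\ $(x,\lambda)$ the form $\alpha$ is admissible on $H_{x,\lambda}$, and $s$ is separately $\alpha$-holomorphic there in the coordinates $(z_1,z_2)$.

For fixed $x$, the functions $(z_1,z_2,\lambda)$ are holomorphic coordinates on $\bigcup_\lambda H'_{x,\lambda}$. Since $|z_1-x_1|\geq1$, this change of coordinates and its inverse have derivatives bounded independently of $x$. By (\ref{slice}), (\ref{onX}) and Chebyshev's inequality, the set $S_x$ of those $\lambda$ for which
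$$\cN(\alpha,H'_{x,\lambda})\leq Ce,\qquad\int_{H'_{x,\lambda}\cap\cX}\ell(s)\leq C$$
has at least half the measure of $D_1^{n-2}$.

Let $\lambda\in S_x$. Cover $\{3\leq|z_1|\leq6\}\times\bar D_1$ by a fixed finite family of small bidiscs, and apply Lemma \ref{fill} (2) to each of them after a translation and a dilation. For small $e$, this bounds the integral of $\ell(s)$ over that part of $H_{x,\lambda}$ by $C$. Now apply Lemma \ref{max} on the lines $z_2=\mathrm{const}$ in $H_{x,\lambda}$, and integrate in $z_2$. For a.e.\ $(x,\lambda)$ with $\lambda\in S_x$ we get
$$\int_{D_1}\ell\big(s(x_1,z_2,x'')\big)\,dz_2\leq C\big(1+\cN(\alpha,H_{x,\lambda})\big).$$
Integrate over these pairs $(x,\lambda)$. For each fixed $\lambda$, (\ref{slice}) gives $\int\cN(\alpha,H_{x,\lambda})\,dx\leq Ce$. Hence $\int_{D_1^n}\ell(s)\leq C$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{main}]
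Here $G$ is arbitrary. The ratio of two weakly holomorphic sections is separately holomorphic, so (2) follows from Lemma \ref{hartogs}. Call the resulting holomorphic bundle $Q$.

Work in a chart and a trivialization. For a point $x$ and $0\leq l\leq k$ put
$$e_l(\rho)=\rho^{\,l+1-2n/p}\|\nabla^l\alpha\|_{L^p(x+B_\rho)}.$$
This is the $L^p(B_1)$-norm of the $l$-th derivative of the pull-back of $\alpha$ by $z\mapsto x+\rho z$. We have $e_k(\rho)^p=\rho^{\nu-2n}\int_{x+B_\rho}|\nabla^k\alpha|^p$. Let $Z$ be the set of points $x$ at which this does not tend to $0$ with $\rho$. If $\nu\geq2n$, then $Z$ is empty. Otherwise $\cH^{2n-\nu}(Z)=0$ \cite[section 2.4.3]{EG}. Poincar\'e's inequality gives
$$e_l(\rho/2)\leq2^{-l-1}e_l(\rho)+Ce_{l+1}(\rho)\qquad(l<k).$$
So for $x\notin Z$ all the $e_l(\rho)$ tend to $0$. By Lemma \ref{group}, Theorem \ref{eff} applies to the universal cover of the identity component of $G$. Projecting the solution to $G$, we see that $x\notin\Sigma_J$.

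Thus $\Sigma_J\subset Z$. In particular $\Sigma_J$ is empty if $n=2$, and $\cH^{2n-4}(\Sigma_J)=0$ in general. In any chart almost every line misses $\Sigma_J$. So, for $W$ open, a weakly holomorphic section on $W\setminus\Sigma_J$ is weakly holomorphic on $W$. This has two consequences.

First, $\Sigma_J$ is exactly the set of points with no neighborhood $W$ such that $Q$ is trivial on $W\setminus\Sigma_J$. By Proposition \ref{ext} (2) it is analytic. Since $\Sigma_J\subset Z$, its real dimension is less than $2n-\nu$. This proves (1).

Second, the sheaf in (3) is the direct image of its restriction to $U\setminus\Sigma_J$. By Lemma \ref{hartogs} that restriction is the holomorphic vector bundle associated with $Q$. So (3) follows from Proposition \ref{ext} (1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{YM}]
Work in a chart and a smooth unitary frame. Outside a set of $\cH^{2n-4}$-measure zero, which is empty if $n=2$, we have $\rho^{4-2n}\int_{x+B_\rho}|F_A|^2\to0$. At such a point Lemma \ref{radial} gives unitary gauge transformations $\gamma\in W^{1,2}(x+B_\rho)$ for which $\rho^{2-2n}\int_{x+B_\rho}|A^\gamma|^2$ tends to $0$ as well. For small $\rho$, case (U) of Theorem \ref{eff} gives a weakly holomorphic frame $s$ for $A^\gamma$ near $x$. Then $\gamma s$ is such a frame for $A$.

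So frames exist locally outside a closed set $\Sigma$ with $\cH^{2n-4}(\Sigma)=0$. By Lemma \ref{hartogs} our sheaf is locally free of rank $r$ there. As in the previous proof, it equals the direct image of this restriction, and Proposition \ref{ext} (1) applies.
\end{proof}

The next lemma does not assume $\bp\alpha+\alpha\wedge\alpha=0$.

\begin{lm}\label{sobreg}
Let $n\geq2$, $2n\leq q<\infty$ and $\alpha\in L^q_\loc$. Let $s$ be an $\SL(r,\C)$-valued separately $\alpha$-holomorphic map with $\ell(s)\in L^1_\loc$. If $q>2n$, then $s^{\pm1}\in W^{1,q}_\loc$. If $q=2n$, then $s^{\pm1}\in W^{1,t}_\loc$ for all $t<2n$.
\end{lm}
\begin{proof}
Apply Lemma \ref{max}, with $\cN$ the $L^q$-norm, in each variable in turn. This gives $\ell(s)\in L^q_\loc$, so $u=\ell(s)^2\in L^1_\loc$. We may therefore integrate (\ref{subsol}) over the lines and add over the $n$ directions. We get $\Delta u\geq\mathrm{div}\,\beta-C|\alpha|^2$ with $|\beta|\leq C|\alpha|$. By the Calder\'on-Zygmund estimates there is locally a function $w\in W^{1,q}+W^{2,q/2}\subset W^{1,q}$ such that $u-w$ is subharmonic. So $u\leq C+w$ locally.

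If $q>2n$, then $s$ is locally bounded. If $q=2n$, Trudinger's inequality gives $s\in L^t_\loc$ for all finite $t$. By Fubini's theorem (\ref{eq}) now holds in the sense of distributions, and elliptic regularity gives the claim for $s$. The transpose of $s^{-1}$ solves an equation of the same kind.
\end{proof}

\begin{proof}[Proof of Corollary \ref{reg}]
Let $\fg_J=0$. In the proof of Theorem \ref{main}, with $(k,p)=(0,q)$, the set $Z$ is empty. So Theorem \ref{eff} and Lemma \ref{sobreg} give sections of the stated class near every point. In (1) we apply them to the universal cover, and in (2) to $\GL(r,\C)\subset\SL(r+1,\C)$. All other sections differ from these by holomorphic maps.

If $\alpha$ has H\"older-Zygmund class $\kappa$ and $s$ has class $t>0$, then (\ref{eq}) shows that $s$ has class $1+\min(t,\kappa)$. Iteration gives class $\kappa+1$. If $\alpha\in W^{1,n}_\loc$, then $\alpha s$ and $s^{-1}\alpha$ lie in $W^{1,t}_\loc$ for all $t<n$, so $s^{\pm1}\in W^{2,t}_\loc$.

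Conversely, let a section exist. In (1) it is continuous, so after multiplication by a constant it lifts locally to the universal cover. In both cases we get a matrix solution with $s^{\pm1}\in W^{1,2}$. Then $\alpha=-\bp s\,s^{-1}$ gives $\bp\alpha=\bp s\wedge\bp(s^{-1})=-\alpha\wedge\alpha$.
\end{proof}

\begin{re}
Theorem \ref{eff} also has a converse when $4\leq\nu<2n$. Let $\alpha\in W^{k,p}$, and let $s$ be a $G$-valued separately $\alpha$-holomorphic map with $\ell(s)\in L^1$. Lemma \ref{sobreg} and the last computation apply on almost every plane. Hence $\bp\alpha+\alpha\wedge\alpha=0$.
\end{re}

\section{Optimality}

\subsection{The threshold \texorpdfstring{$\nu=4$}{4}}

\begin{proof}[Proof of Theorem \ref{sharp} (1)]
It is enough to treat $n=2$ and to exclude separately $\alpha$-holomorphic frames. Indeed, such a frame for the pull-back to $\C^n$ restricts to one on almost every $(z_1,z_2)$-plane.

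Let $\eta=|z|^{-4}(\bar z_1d\bar z_2-\bar z_2d\bar z_1)$. This form is $\bp$-closed on $\C^2\setminus\{0\}$. By the Bochner-Martinelli formula, for holomorphic $f$ the integral of $f\eta\wedge dz_1\wedge dz_2$ over a small sphere around $0$ is a fixed non-zero multiple of $f(0)$. Let $\psi_0\geq0$ have compact support, be smooth outside $0$, and equal $-3\log|z|$ near $0$. Choose a dense sequence $(x_j)_{j\geq1}$ in $\C^2$, put $r_j=2^{-j}$, and define
$$\psi_j(z)=\psi_0\Big(\frac{z-x_j}{r_j}\Big),\qquad\psi=\sum_{j\geq1}\psi_j,\qquad\beta_j=r_j^4\,e^{-\psi}\,\eta(z-x_j).$$

For $lq<4$ we have $\|\nabla^l\psi_j\|_{L^q}=Cr_j^{4/q-l}$. So $\psi\in W^{3,q}$ for all $q<4/3$. For $q<2$, the functions $e^{-(\psi-\psi_j)}$ form a bounded family in the algebra $W^{2,q}_\loc\cap L^\infty$. The derivatives of order $l\leq2$ of $r_j^4e^{-\psi_j}\eta(z-x_j)$ are bounded by $Cr_j|z-x_j|^{-l}$. So $\beta_j=O(r_j)$ in that algebra. For $c=(c_j)\in[0,1]^{\mathbb N}$ the form
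$$\alpha_c=\begin{pmatrix}\bp\psi&\sum_j c_j\beta_j\\0&0\end{pmatrix}$$
thus lies in $W^{2,q}_\loc$ for all $q<4/3$. By the Sobolev embedding it lies in $W^{k,p}_\loc$ whenever $(k+1)p<4$. Since $\bp\beta_j+\bp\psi\wedge\beta_j=0$ a.e., we have $\bp\alpha_c+\alpha_c\wedge\alpha_c=0$. We show that almost every $c$, for the product Lebesgue measure, has the required property.

If a column vector $(t,f)$ is separately $\alpha_c$-holomorphic, then $f$ is holomorphic by Lemma \ref{hartogs}. For a bidisc $W$ and a point $x_j\in W$, let $N_{W,j}$ be the set of $c$ for which such a vector exists on $W$ with $f(x_j)\neq0$. It is the projection of a Borel set, so it is measurable (section \ref{meas}).

Suppose that $c,c'\in N_{W,j}$ differ at most in the $j$-th entry, and let $(t,f)$, $(t',f')$ be corresponding vectors. Put $v=e^\psi(f't-ft')$. On almost every line $\psi\in W^{1,3}$, and
$$\bp v=(c'_j-c_j)\,r_j^4\,ff'\,\eta(z-x_j).$$
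Away from $x_j$ the right hand side is locally $\bp$ of a smooth function. By Lemma \ref{hartogs}, $v$ is smooth on $W\setminus\{x_j\}$. Stokes' theorem on a sphere around $x_j$ gives $(c'_j-c_j)f(x_j)f'(x_j)=0$. So $c=c'$.

By Fubini's theorem $N_{W,j}$ is a null set. Choose $c$ outside all the $N_{W,j}$, where $W$ runs over the bidiscs with rational center and radius. Then on every such $W$ the second entry of every solution vanishes on a dense set, hence identically. So there is no invertible matrix solution on any open set.
\end{proof}

\begin{re}\label{YMsharp}
The unitary connection $A=\alpha_c-\alpha_c^*$ is of class $L^2_\loc$, and its curvature is of type $(1,1)$ and lies in $L^q_\loc$ for every $q<2$. So Theorem \ref{YM} fails for each such $q$.
\end{re}

\subsection{The codimension of the singular set}

\begin{proof}[Proof of Theorem \ref{sharp} (2)]
For $z\in\C^m\setminus\{0\}$ let $\Pi(z)$ be the orthogonal projection onto $\C z$. The operator
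$$\Pi\circ\bp\circ\Pi+(I-\Pi)\circ\bp\circ(I-\Pi)=\bp+\alpha,\qquad\alpha=(2\Pi-I)\bp\Pi,$$
is the Dolbeault operator of $\cO z\oplus(\cO^m/\cO z)$. The coefficients of $\alpha$ are homogeneous of degree $-1$. So $\alpha\in W^{k,p}_\loc(\C^m)$ for $(k+1)p<2m$, and $\bp\alpha+\alpha\wedge\alpha=0$ in both senses. Pull $\alpha$ back to $\C^n$. Then $\Sigma_J\subset\{0\}\times\C^{n-m}$.

Suppose that a weakly holomorphic frame exists near a point of this subspace. It is smooth off the subspace, by Lemma \ref{hartogs}. So the bundle above, and its dual, are trivial on a punctured ball in $\C^m$. The dual is $\cO\oplus\mathcal S$, where $\mathcal S$ is the kernel of $(z_1,\dots,z_m):\cO^m\to\cO$. By Hartogs' theorem $\cO\oplus\mathcal S$ is then free at $0$, and so is $\mathcal S$. This gives a free resolution of length $2$ of the residue field of $\cO_{\C^m,0}$. But that module has projective dimension $m\geq3$.
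\end{proof}

\section{Appendix}

\subsection{Measurability}\label{meas}

For a bounded domain $\Omega$ and a Polish space $Y$, let $L^0(\Omega,Y)$ be the Polish space of measurable maps with the topology of convergence in measure. We have $L^0(\Omega'\times\Omega,Y)=L^0(\Omega',L^0(\Omega,Y))$. If $S\subset Y$ is Borel, the measure of $f^{-1}(S)$ is a Borel function of $f\in L^0(\Omega,Y)$. Indeed it is semicontinuous when $S$ is open, and the monotone class theorem applies.

On a disc, the pairs $(a,s)$ such that $a\in L^2_\loc$ and $s$ is a solution form a Borel set, since they are described by countably many bounds and integral identities. By the previous paragraph, the pairs $(\alpha,s)$ on a polydisc such that $s$ is separately $\alpha$-holomorphic also form a Borel set. This justifies our uses of Fubini's theorem.

The projection of a Borel subset of a product of Polish spaces is universally measurable. By the Jankov-von Neumann theorem, the subset has a universally measurable section over this projection \cite[18.1 and 21.10]{Ke}. This gives the measurable choices in Steps 1 and 4 of the proof of Theorem \ref{eff}.

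\subsection{Unitary gauges for \texorpdfstring{$L^2$}{L2} connections}

In this subsection $A$ is a $\mathfrak u(r)$-valued $1$-form of class $L^2$, and $F=dA+A\wedge A\in L^2$. Then $dA\in L^1$. For $\gamma\in W^{1,2}$ with values in $\U(r)$, the product rule shows that $A^\gamma=\gamma^{-1}d\gamma+\gamma^{-1}A\gamma$ has curvature $\gamma^{-1}F\gamma$. The next two lemmas allow us to dispense with the slice condition of \cite{PeR}. Radial gauges are constructed in that paper under the slice condition.

\begin{lm}\label{radial}
If $A$ is defined near the closure of a ball $B\subset\R^m$ of radius $\rho$, there is $\gamma\in W^{1,2}(B,\U(r))$ with $\|A^\gamma\|_{L^2(B)}\leq C\rho\|F\|_{L^2(B)}$.
\end{lm}
\begin{proof}
The mollifications $A_j$ converge to $A$ in $L^2(B)$, and their curvatures $F_j$ converge to $F$ in $L^1(B)$. Put $Tf(x,y)=\int_0^1|f|((1-t)y+tx)\,dt$. One of $t$, $1-t$ is at least $1/2$, so
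$$\|Tf\|^q_{L^q(B\times B)}\leq2^m\,\mathrm{vol}(B)\,\|f\|^q_{L^q(B)}\qquad(q=1,2).$$
After passing to a subsequence, we can choose $y$ such that $TF_j(\cdot,y)\to TF(\cdot,y)$ in $L^1$ and $\|TF(\cdot,y)\|_2\leq C\|F\|_2$. The radial gauge $\gamma_j$ of $A_j$ with center $y$ satisfies $|d\gamma_j+A_j\gamma_j|\leq C\rho\,TF_j(\cdot,y)$. So $(\gamma_j)$ is bounded in $W^{1,1}$, and a subsequence converges a.e.\ to a unitary map $\gamma$. In the limit $|d\gamma+A\gamma|\leq C\rho\,TF(\cdot,y)$.
\end{proof}

\begin{lm}\label{uhl}
There are $\ve,C>0$ such that, if $A$ is defined on $B_2\subset\R^4$ and $\|F\|_{L^2}\leq\ve$, there is $\gamma\in W^{1,2}(B_1,\U(r))$ with $\|A^\gamma\|_{W^{1,2}(B_1)}\leq C\|F\|_{L^2}$.
\end{lm}
\begin{proof}
For smooth connections on $\bar B_1$ this is Uhlenbeck's theorem \cite{Uh}. We reduce to that case by the projector construction familiar from almost flat bundles.

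For small $\tau$, cover $\bar B_1$ by balls $O_i$ of radius $\tau$ such that the balls $7O_i$ have bounded overlap. Choose smooth real functions $\chi_i$ supported in $O_i$, with $\sum\chi_i^2=1$ on $\bar B_1$ and $|d\chi_i|\leq C/\tau$. Let $\gamma_i$ be given by Lemma \ref{radial} on $5O_i$. If $O_i$ meets $O_j$, let $c_{ij}$ be the mean of $\gamma_i^*\gamma_j$ over $O_i\cup O_j$. Consider the row of blocks $V=(\chi_i\gamma_i)_i$ and the smooth Hermitian block matrix $Q=(\chi_i\chi_jc_{ij})_{i,j}$.

Fix an index $l$ and put $\delta_l=\|F\|_{L^2(7O_l)}$. If $O_i$ meets $O_l$, then $\|d(\gamma_l^*\gamma_i)\|_{L^2(3O_l)}\leq C\tau\delta_l$. By Poincar\'e's inequality there is a constant $u_i\in\U(r)$ with $\|\gamma_l^*\gamma_i-u_i\|_{L^2(3O_l)}\leq C\tau^2\delta_l$. Since the dimension is $4$, it follows that $|c_{ij}-u_i^*u_j|\leq C\delta_l$. On $O_l\cap B_1$ put $V_l=(\chi_iu_i)_i$ and $Q_l=V_l^*V_l$. Then
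\begin{equation}\label{rem}
\gamma_l^*V=V_l+R_l,\qquad\|R_l\|_2+\tau\|dR_l\|_2\leq C\tau^2\delta_l .
\end{equation}
We have $V_lV_l^*=I$ and $V_l\,dV_l^*=0$. So $Q_l$ is the projection onto a subbundle of rank $r$ whose induced connection is flat. Moreover $|Q-Q_l|+\tau|dQ-dQ_l|\leq C\delta_l$. For small $\ve$, the spectral projection $\Pi$ of $Q$ for the eigenvalues $>1/2$ is therefore smooth of rank $r$, and
\begin{equation}\label{proj}
|\Pi-Q_l|+\tau|d\Pi-dQ_l|\leq C\delta_l .
\end{equation}

The curvature $\Pi\,d\Pi\wedge d\Pi$ of the image of $\Pi$ is bounded by $C\delta_l\tau^{-2}$ on $O_l\cap B_1$. So its $L^2$-norm on $B_1$ is at most $C\|F\|_2$. By Uhlenbeck's theorem this bundle has a unitary frame $\sigma$, with $\sigma^*\sigma=I$ and $\sigma\sigma^*=\Pi$, whose connection form $A'=\sigma^*d\sigma$ satisfies $\|A'\|_{W^{1,2}}\leq C\|F\|_2$.

Put $\Phi=V\sigma$, a bounded $r\times r$ matrix. Since $d\sigma=d\Pi\,\sigma+\sigma A'$, on $O_l\cap B_1$ we have
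$$\gamma_l^*(d\Phi+A\Phi-\Phi A')=\big[(dV_l+V_l\,d\Pi)\Pi+dR_l+R_l\,d\Pi+A^{\gamma_l}\gamma_l^*V\big]\sigma .$$
Now $(dV_l+V_l\,dQ_l)Q_l=0$. So, by (\ref{rem}) and (\ref{proj}), the right hand side has $L^2$-norm at most $C\tau\delta_l$. Similarly $\Phi^*\Phi-I=\sigma^*(V^*V-\Pi)\sigma$ has $L^2$-norm at most $C\tau^2\delta_l$. Summing the squares over $l$, we see that both $d\Phi+A\Phi-\Phi A'$ and $\Phi^*\Phi-I$ tend to $0$ in $L^2(B_1)$ as $\tau\to0$. Along a subsequence $\Phi$ and $A'$ converge weakly in $W^{1,2}$ and strongly in $L^2$. The limit $\gamma$ of $\Phi$ is unitary, and $A^\gamma$ is the limit of $A'$.
\end{proof}

\subsection{Extension of bundles across small closed sets}

Let $N$ be a closed set with $\cH^{2n-2}(N)=0$. Almost every line misses $N$. By Lemma \ref{hartogs}, holomorphic functions extend across $N$. So do sections of reflexive coherent sheaves, since such a sheaf is locally the kernel of a map of free sheaves. The complement of $N$ in a ball is connected and simply connected, because almost every small translate of a smooth path or $2$-disc misses $N$.

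We use the following case of Siu's theorem \cite{Si}. Let $\Delta\subset\C^{n-2}$ be a polydisc, $\Delta'\subset\Delta$ a non-empty open set, and $S=(D_1^2\setminus\bar D_{1/2}^2)\times\Delta$. Then every holomorphic vector bundle on $S\cup(D_1^2\times\Delta')$ extends to a coherent sheaf on $D_1^2\times\Delta$.

\begin{pr}\label{ext}
Let $n\geq3$, let $\Sigma\subset U$ be closed with $\cH^{2n-4}(\Sigma)=0$, and let $\iota:U\setminus\Sigma\to U$ be the inclusion.
\begin{enumerate}
\item For a holomorphic vector bundle $\cF$ on $U\setminus\Sigma$, the sheaf $\iota_*\cF$ is coherent and reflexive.
\item Let $Q$ be a holomorphic principal bundle on $U\setminus\Sigma$, with any complex structure group. The points with no neighborhood $W$ such that $Q$ is trivial on $W\setminus\Sigma$ form an analytic subset of $U$.
\end{enumerate}
\end{pr}
\begin{proof}
(1) Let $x\in\Sigma$. In a chart, almost every complex $2$-plane through $x$ meets $\Sigma$ only at $x$. So $x$ has a coordinate neighborhood $\Omega=D_1^2\times\Delta$ in which $S$ misses $\Sigma$. The projection of $\Sigma\cap\Omega$ to $\Delta$ is closed and has measure zero. By Siu's theorem there is a coherent sheaf $\tilde\cF$ on $\Omega$ which agrees with $\cF$ on $S$. Replacing it by its double dual, we may assume that it is reflexive.

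\begin{cl}
Let $\Sigma'\subset\Omega\setminus S$ be closed in $\Omega$, with $\cH^{2n-4}(\Sigma')=0$. Every section over $S$ of a holomorphic vector bundle on $\Omega\setminus\Sigma'$ extends uniquely to $\Omega\setminus\Sigma'$.
\end{cl}

Indeed, let $D_1\times\{z'\}$ be a disc which misses $\Sigma'$. Trivialize the bundle on the product of $D_1$ with a small polydisc around $z'$. Expand the section in a Laurent series in $z_1$ on $\frac12<|z_1|<1$. By Hartogs' theorem the negative coefficients vanish on the planes $D_1^2\times\{y\}$ which miss $\Sigma'$. These planes are dense, so those coefficients vanish identically. Thus the section extends to the union of all such discs. The complement of this union is closed and $\cH^{2n-2}$-null, hence removable. This proves the claim.

Shrink $\Omega$ slightly, so that $\tilde\cF$ has a finite presentation. By the claim its generators extend to sections of $\cF$, and the relations persist. We get a morphism $\phi:\tilde\cF\to\cF$ on $\Omega\setminus\Sigma$ which is the identity on $S$. Let $\Sigma'$ be the union of $\Sigma\cap\Omega$ and the singular set of $\tilde\cF$, which has codimension at least $3$. By the claim $(\det\phi)^{-1}$ extends from $S$ to $\Omega\setminus\Sigma'$. So $\phi$ is an isomorphism there. Both $\tilde\cF$ and $\iota_*\cF$ are the direct images of their restrictions to $\Omega\setminus\Sigma'$. Hence they are isomorphic.

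(2) Consider the Atiyah sequence $0\to\mathrm{ad}\,Q\to\mathrm{At}\,Q\to T_U\to0$ on $U\setminus\Sigma$. Let $Z$ be the set where $\iota_*\mathrm{ad}\,Q$ is not locally free or $\iota_*\mathrm{At}\,Q\to T_U$ is not surjective. By (1) it is analytic. If $Q$ is trivial on $W\setminus\Sigma$, then $W$ misses $Z$.

Conversely, let $x\notin Z$, and let $W$ be a small coordinate ball centered at $x$. The sequence splits on $W\setminus\Sigma$, so $Q$ has a holomorphic connection there. Its curvature $\Theta$, the induced connection $\nabla$ on $\mathrm{ad}\,Q$ and the bracket all extend to the vector bundle $\iota_*\mathrm{ad}\,Q$ on $W$. Trivialize this bundle by radial parallel transport. Let $\zeta=\sum z_j\p_j$. The Lie derivative $L_\zeta$ commutes with the contraction $i_\zeta$, and it is invertible on holomorphic forms of positive degree on $W$. Put $\xi=-L_\zeta^{-1}i_\zeta\Theta$, so that $i_\zeta\xi=0$, and add $\xi$ to the connection. The new curvature $\Theta'=\Theta+d_\nabla\xi+\frac12[\xi\wedge\xi]$ satisfies $i_\zeta\Theta'=i_\zeta\Theta+L_\zeta\xi=0$. The Bianchi identity then gives $L_\zeta\Theta'=0$, so $\Theta'=0$. Thus $Q$ is flat on the simply connected set $W\setminus\Sigma$, and hence trivial there.
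\end{proof}

\end{document}
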